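# Endoscopic Functoriality for Quasi-split Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Langlands' endoscopic lifting for every quasi-split reductive group over a number field, for automorphic representations with a suitable supercuspidal or Steinberg local component.

## 1. Introduction

Let $F$ be a number field with adele ring $\mathbb A$, and let $G$ be a connected quasi-split reductive group over $F$, with $L$-group ${}^LG=\widehat G\rtimes W_F$. An endoscopic datum $\mathbf H=(H,s,\xi)$ consists of a quasi-split group $H$, a semisimple element $s\in\widehat G$ and an $L$-embedding
$$\xi:{}^LH\longrightarrow{}^LG$$
which identifies $\widehat H$ with the connected centralizer of $s$, subject to the conditions of [LS, 1.2]. In general $\xi$ exists only after $G$ is replaced by a $z$-extension, and we assume that this has been done if necessary. We always take $\xi(W_F)$ to have bounded projection to $\widehat G$.

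For an automorphic representation $\sigma$ of $H(\mathbb A)$, write $c(\sigma_v)$ for its Satake class at an unramified place $v$. Langlands' conjecture on endoscopic lifting asserts that the classes $\xi(c(\sigma_v))$ belong to an automorphic representation of $G(\mathbb A)$. The essential case is that in which $\mathbf H$ is elliptic and $\sigma$ lies in the discrete spectrum.

We establish this for all $G$ and all elliptic $\mathbf H$, under a local hypothesis on $\sigma$. Call an irreducible representation of a $p$-adic group **stably supercuspidal** if it occurs in a finite direct sum of irreducible supercuspidal representations whose character $\Theta$ is stable.

**Main Theorem.** *Let $\mathbf H$ be an elliptic endoscopic datum for $G$, and let $\sigma$ be an irreducible unitary representation in the discrete spectrum of $H$. Let $U$ be a set of finite places at each of which $\mathbf H$ remains elliptic. Assume one of the following:*

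*(a) $U=\{u\}$ and $\sigma_u$ is stably supercuspidal;*

*(b) $U=\{u\}$, $\sigma_u$ is a twist of the Steinberg representation, and $H_{\rm der}$ is almost simple over $F_u$;*

*(c) $U$ consists of two places, at both of which $H_{\rm der}$ is split and $\sigma$ is a twist of the Steinberg representation.*

*Then there is an automorphic representation $\pi$ of $G(\mathbb A)$ such that:*

*(i) $c(\pi_v)=\xi(c(\sigma_v))$ for almost all $v$.*

*(ii) The infinitesimal character of $\pi_\infty$ is the image under $\xi$ of that of $\sigma_\infty$.*

*(iii) $\pi$ is a summand of a representation unitarily induced from the discrete spectrum of a Levi subgroup, possibly $G$ itself.*

*(iv) In case (a), if the local transfer of $\Theta$ to $G(F_u)$ is a linear combination of supercuspidal characters, then $\pi$ is cuspidal.* ∎

Nothing is assumed outside $U$. Thus $F$ is arbitrary, $\sigma$ may be arbitrarily ramified, and $\sigma$ need not be generic, tempered or cohomological. Every supercuspidal representation of a split group of type $A$ is stably supercuspidal. So are the regular supercuspidal representations of any tame group when the residue characteristic is large [FKS].

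The theorem falls short of the full conjecture, since we cannot remove the hypothesis at $U$. Its proof uses Arthur's stabilization of the trace formula, and hence the weighted fundamental lemma. That lemma is due to Chaudouard–Laumon [CL] for split groups, and the non-split case is the subject of a preprint of Halleck-Dubé [HD]. A reader who prefers not to rely on this preprint should regard the Main Theorem as conditional on the same lemma as [A2]. Our local results do not use it.

Endoscopic lifting was first established for $\mathrm{SL}_2$ by Labesse–Langlands [LL]. Rogawski [R] treated $\mathrm U_3$, Arthur [A3] and Mok [M] the classical groups, and Xu [X2] obtained results for similitude groups. The lifting from $\mathrm{PGL}_3$ to $G_2$ was studied by Gan–Savin [GS] using theta correspondences, and by Takanashi [T] using the trace formula. Weak liftings in particular twisted settings are obtained in [Sh] and [Tr]. These works exploit features of the groups concerned, such as a comparison with $\mathrm{GL}_N$ or a minimal representation. Our argument is uniform in $G$. It gives, for instance, liftings of Maass forms along
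$$\mathrm{SL}_9(\mathbb C)\longrightarrow E_8(\mathbb C)\qquad\text{and}\qquad \mathrm{SL}_5(\mathbb C)\times\mathrm{SL}_5(\mathbb C)\longrightarrow E_8(\mathbb C),$$
for which we know of no earlier construction.

The stable trace formula does not by itself imply the lifting, because the contribution of $\sigma$ might cancel in two ways. First, it might cancel against the unknown stable term of $G$. The hypothesis at $U$ prevents this, by two known devices. One is the use of unstable test functions to isolate endoscopic terms, as in Hales [Ha] and Arthur [A1]. The other is the use of stabilizing functions, as in Kottwitz [K2], Labesse [L] and Kret–Shin [KrS].

Second, it might cancel against other representations, of $H$ or of other endoscopic groups, with the same Satake classes in ${}^LG$. Transfer is not surjective on test functions, so linear independence of characters on $H$ does not exclude this. Our main local result (Theorem 4.2) deals with this difficulty. At each finite place, it provides a function on $G$ which detects $\sigma_v$ and which has, on *every* endoscopic group, a transfer with non-negative trace on *every* irreducible representation. Its proof combines Arthur's theorem on cuspidal functions with Hiraga's formula for Jacquet modules, and needs no local Langlands correspondence. At infinity, we use Shelstad's character identities and an argument with leading exponents.

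Section 2 concerns the normalization of transfer, and Section 3 states the local theorems that we quote. Positivity is proved at the finite places in Section 4 and at the archimedean places in Section 5. The places in $U$ are treated in Section 6. We prove the Main Theorem in Section 7 and apply it to the exceptional groups in Section 8.

## 2. Endoscopic Transfer

In Sections 2–5, $k$ is a local field of characteristic zero and $G$ is a quasi-split $k$-group with simply connected derived group. Its Levi subgroups have the same property, and every endoscopic group admits a bounded $L$-embedding.

Fix a pinning of $G$ over $k$ and a non-trivial additive character of $k$. These determine Whittaker data for $G$ and its standard Levi subgroups. Let $\Delta_{\mathbf H}$ be the Whittaker-normalized transfer factor [KS, 5.3]. We multiply orbital integrals and characters by the square root of the absolute value of the Weyl discriminant, and accordingly omit the term $\Delta_{IV}$.

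A function $f'\in C_c^\infty(H(k))$ is a **transfer** of $f\in C_c^\infty(G(k))$ if
$$SO_\gamma(f')=\sum_\delta\Delta_{\mathbf H}(\gamma,\delta)\,O_\delta(f)$$
for all strongly $G$-regular $\gamma$. Transfers exist [W, N, S]. Only the stable orbital integrals of $f'$ are prescribed, and we shall exploit the remaining freedom. If $\Theta$ is a stable virtual character of $H(k)$, then $f\mapsto\Theta(f')$ is a virtual character $\mathrm{Tran}_{\mathbf H}(\Theta)$ of $G(k)$ [A1, S].

For us, the point of the following standard lemma is that no constants appear in it.

**Lemma 2.1.** *(i) If $\mathbf H'$ and $\mathbf H$ are equivalent, there are a $k$-isomorphism $\alpha:H'\to H$ and a unitary character $\omega$ of $H'(k)$ such that*
$$\Delta_{\mathbf H'}(\gamma,\delta)=\omega(\gamma)\,\Delta_{\mathbf H}(\alpha(\gamma),\delta).$$

*(ii) Let $M$ be a standard Levi subgroup of $G$ with $s\in\widehat M$. Suppose that $\xi^{-1}({}^LM)={}^LL$ for a Levi subgroup $L$ of $H$, so that $\mathbf L=(L,s,\xi)$ is an endoscopic datum for $M$. Then $\Delta_{\mathbf H}=\Delta_{\mathbf L}$ on strongly $G$-regular pairs which match relative to $(M,\mathbf L)$.*

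*Proof.* (i) Conjugating a datum by $\widehat G$ does not change its transfer factor. We may therefore assume that $H'=H$, that $s'\in sZ(\widehat G)$, and that $\xi'$ differs from $\xi$ by a bounded cocycle $a:W_k\to Z(\widehat H)$.

The $\epsilon$-factor and the terms $\Delta_I$, $\Delta_{II}$, $\Delta_{III_1}$ of [LS, §3] do not depend on $a$. Since $G$ is quasi-split, they involve $s$ only through its image in $\widehat G/Z(\widehat G)$. The remaining term $\Delta_{III_2}$ changes by the character of $H(k)$ attached to $a$, which is unitary.

(ii) Let $T\subset M$ be a maximal torus and let $P=MN$ be the standard parabolic subgroup. The Galois group preserves the set of roots of $T$ in $N$. Hence the roots outside $M$ are asymmetric, and their $\chi$-data may be taken to be trivial. Compute both factors using an ordering of the roots compatible with $P$. The Weyl elements which occur lie in the Weyl group of $M$, and the factors agree term by term. ∎

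If $h$ is a function on $H(k)$, we call $\omega\cdot(h\circ\alpha)$ a **transport** of $h$, where $\alpha$ is a $k$-isomorphism and $\omega$ is a unitary character. By (i), a transfer of $f$ to $\mathbf H$ has a transport which is a transfer of $f$ to $\mathbf H'$.

## 3. The Results of Arthur, Hiraga and Shelstad

Suppose first that $k$ is $p$-adic. A function is **cuspidal** if its orbital integrals vanish at the non-elliptic regular semisimple elements. Let $I_{\rm cusp}(G)$ be the space of orbital integrals of cuspidal functions, and let $SI_{\rm cusp}(H)$ be its stable analog. Both carry elliptic inner products. For elliptic $\mathbf H$, the finite group $\mathrm{Out}(\mathbf H)$ of outer self-equivalences acts on $SI_{\rm cusp}(H)$. By Lemma 2.1(i), it acts by transports.

The next theorem is [A1, Prop. 3.5 and §6]; see also [MW, I.4 and XI.5].

**Theorem 3.1.** *(i) Transfer induces an isomorphism*
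$$I_{\rm cusp}(G)\ \cong\ \bigoplus_{\mathbf H}SI_{\rm cusp}(H)^{\mathrm{Out}(\mathbf H)},$$
*where $\mathbf H$ runs over the elliptic data up to equivalence. It is an isometry when the inner product on each summand is multiplied by a suitable positive constant.*

*(ii) If all stable virtual characters of $H(k)$ vanish on a function, then so do all strongly regular stable orbital integrals.*

**Corollary 3.2.** *Let $\mathbf H$ be elliptic and let $h$ be a cuspidal function on $H(k)$. There is a cuspidal function $h^G$ on $G(k)$ with the following properties.*

*(i) If $\mathbf H'$ is not equivalent to $\mathbf H$, then $0$ is a transfer of $h^G$ to $\mathbf H'$.*

*(ii) If $\mathbf H'$ is equivalent to $\mathbf H$, then some finite sum of transports of $h$ is a transfer of $h^G$ to $\mathbf H'$. When $\mathbf H'=\mathbf H$, one of the summands is $h$.*

*Proof.* Take the preimage of $\sum_{x\in\mathrm{Out}(\mathbf H)}x\cdot h$ in Theorem 3.1(i), and use Lemma 2.1(i). If $\mathbf H'$ is not elliptic, its elements match only non-elliptic elements of $G(k)$, so the transfer vanishes in that case too. ∎

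Write $r_P$ for the normalized Jacquet functor of a standard parabolic subgroup $P=MN$. Given any datum $\mathbf H$, consider those $\widehat G$-conjugates of it for which $s\in\widehat M$ and
$$\xi^{-1}({}^LP)={}^LQ,\qquad \xi^{-1}({}^LM)={}^LL,$$
where $Q$ is a standard parabolic subgroup of $H$ with Levi factor $L$. Each of them gives an endoscopic datum $\mathbf L$ for $M$. Up to $\widehat M$-conjugacy there are finitely many such conjugates, and we list the resulting pairs as $(Q_j,\mathbf L_j)$.

The following is due to Hiraga [Hi, Thm. 5.6]; see also [X1, Appendix C].

**Theorem 3.3.** *If $\Theta$ is a stable virtual character of $H(k)$, then each $r_{Q_j}\Theta$ is stable, and*
$$r_P\,\mathrm{Tran}_{\mathbf H}(\Theta)=\sum_j\mathrm{Tran}_{\mathbf L_j}(r_{Q_j}\Theta).$$

We recall why all the coefficients equal $1$ in our normalization. Let $z$ be an element of the split center of $M$ which contracts $N$. By Casselman's theorem on characters of Jacquet modules, the value of the left side at $z^n\delta$, for large $n$, is
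$$\sum_\gamma\Delta_{\mathbf H}(\gamma,z^n\delta)\,\Theta(\gamma).$$
The stable classes $\gamma$ in this sum are partitioned according to $j$. By Lemma 2.1(ii) and Casselman's theorem for $H$, the $j$-th part is the $j$-th term on the right. Both sides are exponential polynomials in $n$, so they also agree at $n=0$.

Now let $k$ be archimedean. A standard module is a representation induced from an irreducible tempered representation of a Levi subgroup, twisted by a strictly dominant real exponent. The standard modules form a basis for the virtual characters. For an $L$-parameter $\phi$ of $H$, let $\Theta_\phi$ be the sum of the standard modules whose Langlands quotients have parameter $\phi$.

**Theorem 3.4.** *(i) The $\Theta_\phi$ form a basis for the stable virtual characters of $H(k)$.*

*(ii) For each $L$-parameter $\Phi$ of $G$, there is a standard module $I_\Phi$ with parameter $\Phi$, depending only on the Whittaker datum, with the following property. For every $\mathbf H$ and every $\phi$ with $\xi\circ\phi$ equivalent to $\Phi$, the virtual character $\mathrm{Tran}_{\mathbf H}(\Theta_\phi)$ is a combination of standard modules with parameter $\Phi$, and $I_\Phi$ has coefficient $1$ in it.*

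These are results of Shelstad. For (i), see [ABV, Lemma 18.11]. For tempered $\phi$, part (ii) is her spectral transfer theorem together with the base-point property of the generic representation [S, III, §11]. The general case follows by twisting and parabolic induction, both of which commute with transfer.

## 4. Totally Positive Functions

In this section $k$ is $p$-adic. Call $h\in C_c^\infty(H(k))$ **positive** if $\operatorname{tr}\tau(h)\ge0$ for every irreducible smooth representation $\tau$, unitary or not. Sums and transports of positive functions are positive. Call $f\in C_c^\infty(G(k))$ **totally positive** if it has a positive transfer to every endoscopic datum of $G$.

Let $H^1\subset H(k)$ be the common kernel of the unramified characters.

**Lemma 4.1.** *For each irreducible supercuspidal representation $\rho$ of $H(k)$, there is a positive cuspidal function $e_\rho$ such that:*

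*(i) $\operatorname{tr}\rho(e_\rho)>0$, and $\operatorname{tr}\tau(e_\rho)=0$ if $\tau$ is irreducible and not supercuspidal;*

*(ii) $O_\gamma(e_\rho)=\overline{\Theta_\rho(\gamma)}\,\mathbf 1_{H^1}(\gamma)$ for elliptic regular $\gamma$.*

*Proof.* An unramified twist does not change $\rho|_{H^1}$, so we may assume that $\rho$ is unitary. For a unit vector $w$, set
$$e_\rho(x)=d(\rho)\,\overline{\langle\rho(x)w,w\rangle}\,\mathbf 1_{H^1}(x),$$
where $d(\rho)$ is the formal degree. This function has compact support.

Any irreducible $\tau$ restricts to a finite direct sum of irreducible representations of $H^1$. The function $e_\rho$ kills those which do not occur in $\rho$. By Schur orthogonality, it has non-negative trace on those which do, and positive trace on at least one of them. This proves positivity and (i). Cuspidality is the Selberg principle, and (ii) is Harish-Chandra's integral formula for the character, with the usual measures on elliptic tori. ∎

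**Theorem 4.2.** *Let $\mathbf H$ be any endoscopic datum for $G$, and let $\tau$ be an irreducible smooth representation of $H(k)$. Then there is a totally positive function $f$ on $G(k)$ which has a positive transfer $f'$ to $\mathbf H$ with $\operatorname{tr}\tau(f')>0$.*

*Proof.* Choose a standard parabolic subgroup $Q$ of $H$, with Levi factor $L$, such that $r_Q\tau$ has an irreducible supercuspidal subquotient $\rho$.

Let $A$ be the identity component of the Galois invariants in $Z(\widehat L)$. The centralizer of $\xi(A)$ in ${}^LG$ is a Levi subgroup ${}^LM$. Choose a cocharacter of $A$ which defines ${}^LQ$ and which is generic enough to have centralizer ${}^LM$ in ${}^LG$. It defines a parabolic subgroup ${}^LP$, which we may assume to be standard after conjugating $\mathbf H$.

Then $(Q,\mathbf L)$ is one of the pairs in Theorem 3.3. Moreover, $\mathbf L$ is elliptic for $M$. Indeed, the identity component of the Galois invariants in $Z(\widehat M)$ contains $\xi(A)$ by construction. It is contained in $\xi(A)$ because it lies in $\xi(\widehat L)$ and commutes with $\xi({}^LL)$.

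Apply Corollary 3.2 to $M$, $\mathbf L$ and $e_\rho$, and put $\varphi=(e_\rho)^M$. Its transfer to any datum of $M$ may be taken to be zero or a sum of transports of $e_\rho$. Thus $\varphi$ is totally positive on $M(k)$.

By the trace Paley–Wiener theorem [BDK], there is a function $r_P^*\varphi\in C_c^\infty(G(k))$ such that
$$\operatorname{tr}\pi(r_P^*\varphi)=\operatorname{tr}(r_P\pi)(\varphi)$$
for all $\pi$ of finite length. We take $f=r_P^*\varphi$.

Let $\mathbf H'$ be any datum for $G$, and let $(Q_j,\mathbf L_j)$ be the pairs attached to $\mathbf H'$ and $P$. Let $\varphi_j$ be the positive transfer of $\varphi$ to $\mathbf L_j$ given by Corollary 3.2, and set
$$f'=\sum_j r_{Q_j}^*\varphi_j .$$
For every stable virtual character $\Theta$ of $H'(k)$, Theorem 3.3 gives
$$\mathrm{Tran}_{\mathbf H'}(\Theta)(f)=\bigl(r_P\mathrm{Tran}_{\mathbf H'}(\Theta)\bigr)(\varphi)=\sum_j(r_{Q_j}\Theta)(\varphi_j)=\Theta(f').$$
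By Theorem 3.1(ii), $f'$ has the same stable orbital integrals as any transfer of $f$. Hence it is itself a transfer of $f$.

If $\tau'$ is an irreducible representation of $H'(k)$, then
$$\operatorname{tr}\tau'(f')=\sum_j\operatorname{tr}(r_{Q_j}\tau')(\varphi_j).$$
Each $r_{Q_j}\tau'$ is a representation of finite length and each $\varphi_j$ is positive. So this is a sum of non-negative terms, one for each irreducible subquotient. When $\mathbf H'=\mathbf H$ and $\tau'=\tau$, the pair $(Q,\mathbf L)$ contributes at least $\operatorname{tr}\rho(e_\rho)>0$. ∎

## 5. The Archimedean Places

Call a virtual character **effective** if it is a finite combination of irreducible characters with non-negative real coefficients.

**Proposition 5.1.** *Let $k$ be a local field of characteristic zero, or a finite product of archimedean fields. Let $\mathbf H_1,\dots,\mathbf H_n$ be endoscopic data for $G$ over $k$, and let $D_i$ be an effective stable virtual character of $H_i(k)$. If some $D_i$ is non-zero, then*
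$$\sum_i\mathrm{Tran}_{\mathbf H_i}(D_i)\ne0 .$$

*Proof.* If $k$ is $p$-adic, evaluate the sum on the function which Theorem 4.2 attaches to a constituent of some $D_i$. The result is positive.

Suppose that $k$ is archimedean. Fix a Euclidean norm on the real span of the character lattice of $G$'s maximal torus, invariant under the Weyl and Galois groups. It induces a norm of the same kind for each $H_i$. For an $L$-parameter $\phi$, let $\|\phi\|$ be the norm of its real Langlands exponent. Since $\xi_i$ is bounded,
$$\|\xi_i\circ\phi\|=\|\phi\|. \tag{5.2}$$

A standard module with exponent $\lambda$ contains its Langlands quotient once. Any other constituent has a dominant exponent $\lambda'$ for which $\lambda-\lambda'$ is a non-zero, non-negative combination of positive roots [BW, IV.4.13]. Therefore
$$\|\lambda\|^2-\|\lambda'\|^2=\|\lambda-\lambda'\|^2+2\langle\lambda-\lambda',\lambda'\rangle>0 .$$
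It follows that an irreducible character equals its standard module plus a combination of standard modules of strictly smaller norm.

Let $R$ be the largest norm of the parameter of a constituent of any $D_i$. By Theorem 3.4(i), we may write
$$D_i=\sum_\phi a_{i,\phi}\,\Theta_\phi .$$
If $\|\phi\|=R$, the preceding paragraph shows that $a_{i,\phi}$ is the coefficient in $D_i$ of each irreducible representation with parameter $\phi$. These coefficients are thus non-negative, and one of them, say $a_{i_0,\phi_0}$, is positive.

Put $\Phi=\xi_{i_0}\circ\phi_0$. By Theorem 3.4(ii), the coefficient of $I_\Phi$ in $\sum_i\mathrm{Tran}_{\mathbf H_i}(D_i)$ is
$$\sum_{(i,\phi):\ \xi_i\circ\phi\sim\Phi}a_{i,\phi}.$$
By (5.2), every $\phi$ in this sum has norm $R$. Hence the sum is positive.

For a product of archimedean fields, take tensor products of standard modules and the orthogonal sum of the norms. The argument is then unchanged. ∎

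## 6. Stabilizing Functions

We return to the setting of the Main Theorem and fix $u\in U$. Let $H_{\rm sc}$ be the simply connected cover of $H_{\rm der}$. For an irreducible representation $\tau$ of $H(F_u)$, let $r(\tau)$ be the sum of the $F_u$-ranks of those $F_u$-simple factors of $H_{\rm sc}$ which act trivially on $\tau$.

**Lemma 6.1.** *There is a cuspidal function $h_u$ on $H(F_u)$, with $\operatorname{tr}\sigma_u(h_u)>0$, such that:*

*(i) $h_u$ has zero transfer to every endoscopic datum of $H$ whose semisimple element is not central;*

*(ii) $\operatorname{tr}\tau(h_u)=0$ if $\tau$ is an irreducible summand of a representation unitarily induced from a proper parabolic subgroup;*

*(iii) in case (a), $h_u$ is positive; in cases (b) and (c), $(-1)^{r(\tau)}\operatorname{tr}\tau(h_u)\ge0$ for every irreducible unitary $\tau$.*

*Every transport of $h_u$ also has properties (i)–(iii).*

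*Proof.* The last assertion is clear. For (i), it suffices to show that the elliptic orbital integrals of $h_u$ are constant on stable classes. Indeed, on an elliptic torus, a non-central endoscopic element defines a non-trivial character of the group indexing the conjugacy classes in a stable class.

In case (a), write $\Theta=\sum n_\rho\Theta_\rho$ with $n_\rho>0$, and take
$$h_u=\sum n_\rho\, e_\rho .$$
All the assertions follow from Lemma 4.1 and the stability of $\Theta$.

In cases (b) and (c), write $\sigma_u=\mathrm{St}\otimes\chi$ with $\chi$ unitary. Let $A$ be the maximal $F_u$-split central torus, put $\overline H=H/A$, and let $d$ be the $F_u$-rank of $\overline H$. Let $e$ be Kottwitz's Euler–Poincaré function on $\overline H(F_u)$ [K2, §2]. It is cuspidal, its elliptic orbital integrals are constant on stable classes, and
$$\operatorname{tr}\tau(e)=\sum_i(-1)^i\dim \mathrm H^i(\overline H(F_u),\tau).$$
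In particular, $\operatorname{tr}\mathrm{St}(e)=(-1)^d$. We take
$$h_u=(-1)^d\,\chi^{-1}\,e\,\mathbf 1_{H^1},$$
which satisfies (i).

Let $\tau$ be irreducible and unitary. By Fourier inversion, $\operatorname{tr}\tau(h_u)$ is a positive multiple of
$$(-1)^d\sum_\eta\operatorname{tr}(\tau\otimes\chi^{-1}\eta)(e).$$
Here $\eta$ runs over the finitely many unitary unramified characters for which $\tau\otimes\chi^{-1}\eta$ is trivial on $A(F_u)$.

The map $H_{\rm sc}(F_u)\to\overline H(F_u)$ has finite kernel and closed normal cocompact image, so restriction is injective on cohomology. By Casselman's theorem [BW, XI.3] and the Künneth formula, the $H_{\rm sc}(F_u)$-cohomology of $\tau$ vanishes unless each simple factor acts trivially or by the Steinberg representation. In that case it is concentrated in degree $d-r(\tau)$. This proves (iii), and shows that $\operatorname{tr}\sigma_u(h_u)>0$.

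Finally, suppose that $\operatorname{tr}\tau(h_u)\neq0$, and let $Q$ be a proper parabolic subgroup, with components $Q_i$ in the simple factors of $H_{\rm sc}$. On the center of the corresponding Levi subgroup of $H_{\rm sc}$, the module $r_Q\tau$ has the single exponent $\prod_i\delta_{Q_i}^{\pm1/2}$. This character is not unitary. Frobenius reciprocity now gives (ii). ∎

The signs in (iii) will be controlled by the next two lemmas.

**Lemma 6.2.** *Let $\sigma'$ be a discrete automorphic representation of a quasi-split group $H'$, and let $J$ be an $F$-simple factor of $H'_{\rm sc}$. If, for some finite place $v$, an $F_v$-simple factor of $J$ acts trivially on $\sigma'_v$, then $J(\mathbb A)$ acts trivially on $\sigma'$.*

*Proof.* Let $J_1$ be the group of $F_v$-points of that factor. Its image is normal in $H'(\mathbb A)$, so the automorphic forms in $\sigma'$ are left invariant under $J(F)J_1$. Since $H'$ is quasi-split, $J_1$ is not compact. By strong approximation, $J(F)J_1$ is dense in $J(\mathbb A)$. ∎

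**Lemma 6.3.** *Assume (b). Let $\mathbf H'$ be a global datum which is equivalent to $\mathbf H$ at $u$. Then no unitary automorphic character $\sigma'$ of $H'(\mathbb A)$ satisfies $\xi'(c(\sigma'_v))=\xi(c(\sigma_v))$ for almost all $v$.*

*Proof.* Suppose that $\sigma'$ does. Choose a place $v$ where this equality holds, all the data are unramified, and $G$, $H$, $H'$ are split. Use a norm as in Section 5.

The real exponent of $\sigma'_v$ is the half-sum $\varrho_{H'}$ of the positive roots. The groups $\widehat H$ and $\widehat H'$ are conjugate in $\widehat G$, so $\|\varrho_{H'}\|=\|\varrho_H\|$. Hence the dominant real exponent $\lambda$ of $\sigma_v$ has norm $\|\varrho_H\|$. Since the spherical function of $\sigma_v$ is bounded, $\lambda$ lies in the convex hull of the Weyl orbit of $\varrho_H$. Therefore $\lambda=\varrho_H$.

By Macdonald's formula, this spherical function does not tend to zero along a strictly dominant ray in $H_{\rm sc}(F_v)$. By the Howe–Moore theorem, some simple factor of $H_{\rm sc}(F_v)$ fixes a non-zero vector of $\sigma_v$. That factor has normal image, so it acts trivially.

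Now $H_{\rm sc}$ is $F$-simple, because it is $F_u$-simple. By Lemma 6.2, it acts trivially on $\sigma_u$. This contradicts (b). ∎

## 7. Construction of the Lifting

We first recall the stable trace formula [A2], in the form given in [A3, §3.3] and [MW, X.8.1].

Let $\nu$ be an infinitesimal character of $G(F_\infty)$, and let $c$ be a family of Satake classes, taken modulo finitely many places. The character $\nu$ determines a character of the connected split central subgroup at infinity, which we assume to be unitary and use to define the discrete spectrum. The $(\nu,c)$-part of the discrete part of the trace formula has the form
$$I^G_{\nu,c}(f)=\sum_\pi m(\pi)\operatorname{tr}\pi(f)+\sum_{\pi}a(\pi)\operatorname{tr}\pi(f). \tag{7.1}$$
Both sums run over representations with invariants $(\nu,c)$. In the first, $m(\pi)$ is the multiplicity in the discrete spectrum. In the second, $a(\pi)\in\mathbb C$, and $\pi$ is a summand of a representation unitarily induced from the discrete spectrum of a proper Levi subgroup. All these representations are automorphic, and only finitely many contribute once the finite part of $f$ is fixed. At infinity, test functions are taken to be finite under a maximal compact subgroup.

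**Theorem 7.2.** *There are stable distributions $S^{H'}_{\nu',c'}$ such that, for every quasi-split $G$,*
$$I^G_{\nu,c}(f)=\sum_{\mathbf H'}\iota(G,\mathbf H')\sum_{(\nu',c')\mapsto(\nu,c)}S^{H'}_{\nu',c'}(f').$$
*Here $\mathbf H'$ runs over the elliptic data up to equivalence, and $f'$ is a transfer of $f$. The constants $\iota(G,\mathbf H')$ are positive, and equal $1$ for $H'=G$.*

If $G_{\rm der}$ is not simply connected, the terms with $H'\ne G$ are defined using $z$-extensions. In that case we only need to know that they vanish when the transfer does.

We now prove the Main Theorem.

**Reduction.** Let $\widetilde G\to G$ be a $z$-extension with kernel $Z$. The element $s$ defines an endoscopic group $\widetilde H$ of $\widetilde G$, which is a central extension of $H$ by $Z$, and $\xi$ extends to ${}^L\widetilde H$. Since $Z$ is an induced torus, these extensions are surjective on rational, local and adelic points. The pullback of $\sigma$ therefore satisfies the same hypotheses as $\sigma$.

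A lifting of this pullback is trivial on $Z(F_v)$ for almost all $v$, because its Satake classes lie in ${}^LG$. By weak approximation it is trivial on $Z(\mathbb A)$, and so it descends to $G$. We may thus assume that $G_{\rm der}$ is simply connected.

Fix a pinning of $G$ over $F$ and a non-trivial character of $\mathbb A/F$. The product of the resulting local transfer factors is the canonical adelic factor which is used in Theorem 7.2 [KS, 7.3]. Choose representatives for the elliptic data, with bounded embeddings, so that $\mathbf H$ is one of them. Let $(\nu,c)$ be the image under $\xi$ of the invariants of $\sigma$.

**The test function.** Let $V$ be a sufficiently large finite set of places, containing $U$, the archimedean places, and the places where $G$, $\mathbf H$, $\sigma$ or the Whittaker datum ramify. Define $f^\infty=\bigotimes_{v<\infty}f_v$ as follows.

- For $u\in U$, let $f_u=(h_u)^G$, as in Lemma 6.1 and Corollary 3.2.
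- For finite $v\in V\smallsetminus U$, let $f_v$ be the function attached to $\sigma_v$ by Theorem 4.2.
- For $v\notin V$, let $f_v$ be the unit of the spherical Hecke algebra.

For $v\notin V$, the transfer of $f_v$ to a ramified datum is zero [K1, Prop. 7.5]. Its transfer to an unramified datum is a transport of the unit, by the fundamental lemma and Lemma 2.1(i). For $\mathbf H$ it is the unit itself.

Let $\mathcal E$ be the set of our representatives which are unramified outside $V$ and equivalent to $\mathbf H$ at every $u\in U$. This set is finite and contains $\mathbf H$. No other datum contributes to Theorem 7.2. For each $\mathbf H'\in\mathcal E$, we have transfers $f'_v$ such that:

- for $u\in U$, $f'_u$ is a sum of transports of $h_u$;
- for finite $v\notin U$, $f'_v$ is positive.

When $\mathbf H'=\mathbf H$, the function $h_u$ is one of the summands of $f'_u$, and $\operatorname{tr}\sigma_v(f'_v)>0$ for all finite $v\notin U$.

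**The endoscopic terms.** Fix $\mathbf H'\in\mathcal E$. Let $\varphi$ be any test function on $H'(F_\infty)$, and put $f'=\varphi\otimes\bigotimes_{v<\infty}f'_v$.

Apply Theorem 7.2 to the group $H'$. By Lemma 6.1(i), all its proper endoscopic terms vanish, so
$$S^{H'}_{\nu',c'}(f')=I^{H'}_{\nu',c'}(f').$$
By Lemma 6.1(ii), the second sum in (7.1) vanishes for $H'$ and $f'$. Consequently
$$\sum_{(\nu',c')\mapsto(\nu,c)}S^{H'}_{\nu',c'}(f')=D_{\mathbf H'}(\varphi),\qquad D_{\mathbf H'}=\sum_{\sigma'}b(\sigma')\,\Theta_{\sigma'_\infty}, \tag{7.3}$$
where $\sigma'$ runs over the discrete automorphic representations of $H'$ whose invariants map to $(\nu,c)$, and
$$b(\sigma')=m(\sigma')\prod_{v<\infty}\operatorname{tr}\sigma'_v(f'_v).$$
The sum defining $D_{\mathbf H'}$ is finite, since the level is fixed and only finitely many infinitesimal characters occur. It is a stable virtual character, since the left side of (7.3) is stable in $\varphi$.

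**Proposition 7.4.** *Each $D_{\mathbf H'}$ is effective, and $D_{\mathbf H}\ne0$.*

*Proof.* The factors of $b(\sigma')$ outside $U$ are non-negative. Expand the product over $U$ into terms of the form
$$\prod_{u\in U}\operatorname{tr}\sigma'_u(h'_u),$$
where $h'_u$ is a transport of $h_u$. We claim that each such term is non-negative.

In case (a), this is Lemma 6.1(iii).

In case (b), the group $H'_{\rm sc}$ is $F_u$-simple. If the term were negative, then $H'_{\rm sc}(F_u)$ would act trivially on $\sigma'_u$. By Lemma 6.2, $\sigma'$ would be a character. Lemma 6.3 excludes this.

In case (c), Lemma 6.2 shows that the factors which act trivially at either place of $U$ come from the same collection of $F$-simple factors of $H'_{\rm sc}$. Since $H'_{\rm sc}$ is split at both places, the two integers $r(\sigma'_u)$ are equal. The two signs in Lemma 6.1(iii) therefore multiply to $1$.

Thus $b(\sigma')\ge0$ in all cases. For $\mathbf H'=\mathbf H$ and $\sigma'=\sigma$, the term with $h'_u=h_u$ for all $u\in U$ is positive, as are all the other factors. Hence $b(\sigma)>0$. ∎

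**Existence.** By Theorem 7.2 and (7.3),
$$I^G_{\nu,c}(f_\infty\otimes f^\infty)=\sum_{\mathbf H'\in\mathcal E}\iota(G,\mathbf H')\,\mathrm{Tran}_{\mathbf H'}(D_{\mathbf H'})(f_\infty).$$
By Propositions 7.4 and 5.1, the right side is a non-zero virtual character of $G(F_\infty)$. Choose $f_\infty$ on which it does not vanish. Then some $\pi$ occurring in (7.1) has non-zero trace on $f_\infty\otimes f^\infty$. This $\pi$ satisfies (i), (ii) and (iii) of the Main Theorem.

**Cuspidality.** Assume (a), and suppose that
$$\mathrm{Tran}_{\mathbf H}(\Theta)=\sum_\tau b_\tau\Theta_\tau$$
with every $\tau$ supercuspidal. Put $f_0=\sum_\tau\overline{b_\tau}\,e_\tau$. Let $g$ be a cuspidal function on $G(F_u)$, with transfer $g'$ to $\mathbf H$. Since $\mathbf H$ is elliptic at $u$, the function $g'\mathbf 1_{H^1}$ is a transfer of $g\mathbf 1_{G^1}$. Lemma 4.1(ii) and the Weyl integration formula then give the following identity of elliptic inner products:
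$$\langle g,f_0\rangle=\mathrm{Tran}_{\mathbf H}(\Theta)(g\mathbf 1_{G^1})=\Theta(g'\mathbf 1_{H^1})=\langle g',h_u\rangle .$$

The stable orbital integrals of $g'$ are invariant under $\mathrm{Out}(\mathbf H)$, which acts unitarily. By Theorem 3.1(i), the last expression equals $C\langle g,f_u\rangle$, with $C>0$ independent of $g$. Hence $f_0$ and $Cf_u$ have the same orbital integrals.

It follows that $\operatorname{tr}\pi_u(f_0)\ne0$, so $\pi_u$ is supercuspidal by Lemma 4.1(i). An automorphic representation with a supercuspidal component is cuspidal. This proves (iv), and with it the Main Theorem. ∎

**Remark.** The hypothesis at $U$ allowed us to choose a function with vanishing stable orbital integrals when $H\neq G$. If $G$ and $H$ are split and $\sigma_v$ is a full principal series, its transfer is again a full principal series, and so is stable. No function at such a place separates $\sigma$ from the stable term of $G$. The argument therefore says nothing about representations which are principal series at every place.

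## 8. Liftings to Exceptional Groups

Let $G$ be split and simple. Delete a vertex from the extended Dynkin diagram of $\widehat G$, and suppose that the remaining diagram has type $A_{n_1-1}\times\cdots\times A_{n_r-1}$. This gives a homomorphism with finite kernel
$$j:\mathrm{SL}_{n_1}(\mathbb C)\times\cdots\times\mathrm{SL}_{n_r}(\mathbb C)\longrightarrow\widehat G .$$
For the exceptional groups, the possibilities are as follows.

| Type of $G$ | $(n_1,\dots,n_r)$ |
|---|---|
| $G_2$ | $(3)$, $(2,2)$ |
| $F_4$ | $(3,3)$, $(2,4)$ |
| $E_6$ | $(3,3,3)$, $(2,6)$ |
| $E_7$ | $(8)$, $(3,6)$, $(2,4,4)$ |
| $E_8$ | $(9)$, $(5,5)$, $(2,8)$, $(2,3,6)$ |

**Theorem 8.1.** *For each $i$, let $\pi_i$ be a cuspidal representation of $\mathrm{PGL}_{n_i}(\mathbb A)$. Assume one of the following:*

*(a) all the $\pi_i$ are supercuspidal at one common finite place;*

*(b) $r=1$ and $\pi_1$ is Steinberg at one finite place;*

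*(c) all the $\pi_i$ are Steinberg at two common finite places.*

*Then there is an automorphic representation $\pi$ of $G(\mathbb A)$ such that, for almost all $v$,*
$$c(\pi_v)=j\bigl(c(\pi_{1,v}),\dots,c(\pi_{r,v})\bigr).$$

*Proof.* The image $\widehat H$ of $j$ is the connected centralizer of the element of finite order attached to the deleted vertex. The split group $H$ dual to it is therefore an endoscopic group of $G$. It is semisimple, and so it is elliptic at every place.

The map $j$ is dual to the isogeny $H\to\prod_i\mathrm{PGL}_{n_i}$. Pull back the cusp forms in $\Pi=\boxtimes_i\pi_i$ along this isogeny. We obtain a non-zero space of cusp forms on $H(\mathbb A)$. Let $\sigma$ be an irreducible constituent. Each $\sigma_v$ is a summand of the pullback of $\Pi_v$, so $c(\sigma_v)=j(c(\Pi_v))$ for almost all $v$.

For strongly regular elements of $\mathrm{PGL}_n(F_u)$, stable conjugacy is ordinary conjugacy. Hence the pullback of $\Pi_u$ has a stable character. If $\Pi_u$ is supercuspidal, it follows that $\sigma_u$ is stably supercuspidal. If $\Pi_u$ is Steinberg, then so is $\sigma_u$. In each case the Main Theorem applies to $\sigma$. ∎
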